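\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\CM}{\mathcal M}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tan}{T_{\rm an}}
\newcommand{\Ran}{\R_{\rm an}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\newcommand{\pf}{\noindent{\bf Proof }}
\newcommand{\head}[1]{\vspace{3mm}\noindent{\bf #1 }}

\title[Not even area is standard]{A question of van den Dries and a conjecture of Schanuel;\\ Not even area is standard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct o-minimal structures by moving the values of classical functions by infinitesimal amounts. In one of them a definable diffeomorphism with Jacobian $1$ maps the unit square onto a smaller rectangle. We also show that a positive answer to van den Dries' transfer question for the exponential function implies the real Schanuel conjecture; by a theorem of Berarducci and Gallinaro the two are then equivalent. Unconditionally, the construction accounts for every sentence true in some o-minimal restricted exponential field, and all these fields are polynomially bounded.
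\end{abstract}

\maketitle

An expansion of an ordered field is {\em o-minimal} when each definable subset of the field is a finite union of points and intervals. The field is then real closed, and a good deal of real analysis can be carried out inside it. Van den Dries asked how far the resemblance to the real numbers goes (see \cite{HP}):

\vspace{2mm}
(*) \hspace{2mm} {\em Suppose that a sentence $\phi$ holds in some o-minimal expansion of a real closed field. Must $\phi$ hold in some expansion of $\la\R,<,+,\cdot\ra$?}
\vspace{2mm}

A prominent case is that of {\em o-minimal exponential fields}, the o-minimal structures $\la R,<,+,\cdot,E\ra$ with $E'=E$ and $E(0)=1$. We call the field {\em restricted} if these equations are imposed on $(-1,1)$ and $E=0$ elsewhere. For sentences about such an $E$, a positive answer to (*) says that every o-minimal exponential field is elementarily equivalent to $\R_{\exp}$. This is known as the Transfer Conjecture.

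Here is the earlier work.

1. Hrushovski and Peterzil \cite{HP} answered (*) negatively. Their sentence describes a divergent solution of a complex differential equation, and it holds in a structure on the Puiseux series due to Lipshitz and Robinson \cite{LR}.

2. Cluckers, Lipshitz and Robinson \cite{CLR} iterated this example. For each $n$ they found a sentence with an o-minimal model on a power series field $\R_n$ of rank $n$, and with none on $\R,\R_1,\dots,\R_{n-1}$.

3. Berarducci and Servi \cite{BS} showed that the Transfer Conjecture implies the decidability of $\R_{\exp}$. Recently, Berarducci and Gallinaro \cite{BG} deduced the Transfer Conjecture and its restricted version from the {\em real Schanuel conjecture}, which says that $\Q(a,e^a)$ has transcendence degree at least $n$ whenever $a_1,\dots,a_n\in\R$ are $\Q$-linearly independent. (See \cite{Kr} for an earlier partial result.) They proved unconditionally that the theory of definably complete restricted exponential fields is model complete, and left its polynomial boundedness open.

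The counterexamples in 1 and 2 need divergent series. We show that (*) already fails for the integrals of elementary calculus. Let $\Tan$ be the theory of $\Ran$, the real field with restricted analytic functions, and let $T_{\rm an,exp}$ be the theory of $\la\Ran,\exp\ra$. The field of real Puiseux series is a model of $\Tan$.

\begin{theorem}\label{area}
Let $N\models\Tan$ and let $\eps\in N$ be a positive infinitesimal. The ordered field $N$ has an o-minimal expansion $\CM$ with the following properties.
\begin{enumerate}
\item There are definable continuous functions $f_0,f_1,f_2$ on $[0,1]$, vanishing at $0$, such that on $(0,1)$
$$f_0'=\frac1{\sqrt{1-x^2}},\qquad f_1'=\frac1{\sqrt{1-x^4}},\qquad f_2'=\frac{x^2}{\sqrt{1-x^4}},$$
and $f_0(1)=2(1-\eps)f_1(1)f_2(1)$.
\item A definable $C^1$ diffeomorphism with Jacobian $1$ maps $(0,1)^2$ onto $(0,1)\times(0,1-\eps)$.
\item Some definable closed $C^1$ one-form on $(0,1)^2$ has no definable primitive in any o-minimal expansion of any elementary extension of $\CM$.
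\end{enumerate}
If $N\models T_{\rm an,exp}$, we may also require that $\CM$ define $\exp$.
\end{theorem}

\noindent{\em Remark } Over $\R$, Euler's identity gives $f_0(1)=2f_1(1)f_2(1)$. Clause (2) is sharp: $\eps$ has to be infinitesimal, since such maps preserve the real-valued measure of Berarducci and Otero \cite{Ma}. Clause (3) shows that Speissegger's Pfaffian closure theorem \cite{Sp} does not extend to arbitrary o-minimal fields.

The last clause gives a single sentence which fails on all the fields of \cite{CLR} at once. It says that Euler's identity fails, and that $E$ is an increasing isomorphism from the additive group onto the positive multiplicative group. It has an o-minimal model, but it is false in every expansion of $\R$ and, by \cite{KKS}, in every expansion of every power series field $\R((t^\Gamma))$.
\vspace{2mm}

The same construction locates the exponential case of (*) exactly.

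\begin{theorem}\label{schanuel}
The following are equivalent.
\begin{enumerate}
\item The real Schanuel conjecture.
\item Every o-minimal exponential field is elementarily equivalent to $\R_{\exp}$.
\item Every o-minimal restricted exponential field is elementarily equivalent to the real one.
\end{enumerate}
\end{theorem}

That (1) implies (2) and (3) is the theorem of \cite{BG}. We prove the converses. We do not decide the Transfer Conjecture, since doing so either way would decide (1).

The construction is as follows. For $N\models\Tan$, let $\m$ be the set of infinitesimals and $\st$ the standard part map. A {\em twist} is a map
$$\lambda=\eps_1\lambda_1+\dots+\eps_r\lambda_r:\R\to\m,$$
where $\eps_\nu\in\m$ and the maps $\lambda_\nu:\R\to\R$ are $\Q$-linear. For finite $x$ put
$$\exp_\lambda(x)=\exp(x+\lambda(\st x)),$$
and define $\sin_\lambda$ and $\cos_\lambda$ in the same way. The map $x\mapsto x+\lambda(\st x)$ is additive and is locally a translation, so these functions satisfy the usual addition laws and differential equations. We will prove that their restrictions are o-minimal. For the restricted exponential they are the only source of nonstandard behavior:

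\begin{theorem}\label{all}
\begin{enumerate}
\item A sentence holds in some o-minimal restricted exponential field if and only if it holds in $\la N,<,+,\cdot,\exp_\lambda|(-1,1)\ra$ for some $N\models\Tan$ and some twist $\lambda$.
\item Every o-minimal restricted exponential field is polynomially bounded.
\end{enumerate}
\end{theorem}

\head{Locality}
It is convenient to prove a little more than o-minimality. Call a partial function $f$ on a real closed field {\em $n$-prepared} if its domain is a union of at most $n$ points and open intervals, such that on each of the intervals
$$\tfrac12\, c\,|x-\theta|^q\le |f(x)|\le 2c\,|x-\theta|^q$$
for some $c\ge0$, some $\theta$ outside the interval, and some rational $q$ of height at most $n$. A formula $\psi(x,y;z)$ is $n$-prepared if every partial function whose graph has the form $\psi(\cdot,\cdot\,;b)$ is. This is a first order condition. A structure is {\em prepared} if every such formula is $n$-prepared for some $n$.

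A prepared structure is polynomially bounded, and it is o-minimal, as one sees by considering the zero function on a definable set. The preparation theorem \cite[Theorem 2.1]{DS} shows that $\Ran$ is prepared.

Let $g_1,\dots,g_m:[0,1]\to R$ be functions, with $R$ real closed. A {\em window of width $\delta$} is the graph of the restriction of some $g_j$ to a set $[c,c+\delta]\cap[0,1]$. A {\em scheme} is a formula in the language of ordered rings with finitely many extra binary predicates. A {\em $\delta$-instance} of a scheme is obtained by interpreting each predicate as a window of width $\delta$.

\begin{fact}\label{local}
Suppose that for every scheme $\psi(x,y;z)$ there is $n$ such that, for all large integers $\ell$, all $1/\ell$-instances of $\psi$ are $n$-prepared. Then $\la R,<,+,\cdot,g_1,\dots,g_m\ra$ is prepared.
\end{fact}

\pf Call $X\subseteq R^d$ {\em local} if there is a finite set $\Psi$ of schemes such that, for all large $\ell$, the set $X$ is a Boolean combination of sets defined by $1/\ell$-instances of members of $\Psi$. The number of instances may grow with $\ell$, but $\Psi$ may not. Polynomial inequalities over $\Q$ and the graphs of the $g_j$ define local sets, and Boolean combinations of local sets are local.

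We check projections by the method of test points (compare \cite{We,Ba}). Let $X\subseteq R^{d}\times R$ be a Boolean combination of $1/\ell$-instances $X_1,\dots,X_M$ of members of $\Psi$. By the hypothesis, for large $\ell$ each fiber $(X_i)_z\subseteq R$ is a finite union of points and intervals, and its number of boundary points is bounded in terms of $\Psi$ alone. Let $b_{ij}(z)$ be the $j$-th boundary point, when it exists. Then $X_z$ is nonempty if and only if it contains some $b_{ij}(z)$, or all points immediately to the right of some $b_{ij}(z)$, or all sufficiently negative points.

Each of these conditions is a Boolean combination of the statement that $b_{ij}(z)$ exists and the same conditions on the sets $(X_{i'})_z$. The latter mention only $X_i$ and $X_{i'}$, so they are instances of finitely many schemes which depend only on $\Psi$. Hence the projection of $X$ is local.

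Thus every $0$-definable set is local. Fixing one large $\ell$, we see that the members of a definable family of subsets of $R$ are unions of boundedly many points and intervals. Finally, write a $0$-definable set of triples $(z,x,y)$ as above, and suppose that its fiber over $z$ is the graph of $f$. Each value $f(x)$ is one of the boundary points $b_{ij}(z,x)$. The graphs of the $b_{ij}$ are instances of finitely many schemes, so for large $\ell$ they are $n$-prepared for some $n$. The set of $x$ where $f(x)=b_{ij}(z,x)$ has boundedly many components. So $f$ is $n'$-prepared, with $n'$ independent of $z$.\qed

\head{Removing a twist}
By an {\em integral of the second kind} we mean a real analytic function $F$ on a neighborhood of $[0,1]$ such that $F'$ is algebraic and the differential $F'(x)dx$ has no residues on the compact Riemann surface of $F'$. These functions will be left untwisted.

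We use the following standard derivations. If $k_0\prec k$ are o-minimal fields and $b\in k\setminus k_0$, extend $b$ to a basis of $k$ over $k_0$ for definable closure, and take the partial derivative with respect to $b$. This gives a derivation $D$ of $k$ over $k_0$ with $Db=1$ and
\begin{equation}\label{der}
D(f(a))=f'(a)Da \quad\text{for every $k_0$-definable $f$ which is $C^1$ near $a$.}
\end{equation}

Now let $k\models\Tan$, let $\n$ be its set of infinitesimals, and let $\Omega$ be the space of K\"ahler differentials of $k$ over $\R$. For $a\in\n$ put
$$\alpha_a=\frac{d(\exp a)}{\exp a}-da,\qquad \beta_a=\cos a\;d(\sin a)-\sin a\;d(\cos a)-da.$$
Both are $\Q$-linear in $a$. Let $\Theta\subseteq\Omega$ be the span of the forms
$$\gamma_{F,a}=d(F(a))-F'(a)\,da,$$
where $F$ is an integral of the second kind and $a\in k$, $0\le a\le1$. The next fact is proved by the method of Ax \cite{Ax}.

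\begin{fact}\label{ax}
If $A$ is a $\Q$-basis of $\n$, then the forms $\alpha_a,\beta_a$ $(a\in A)$ are $k$-linearly independent modulo $\Theta$.
\end{fact}

\pf Extend scalars to $k(i)$, and put $\omega_z=d(e^z)/e^z-dz$ for $z\in\n+i\n$. Then $\alpha_a=\omega_a$ and $i\beta_a=\omega_{ia}$. Suppose that $z_1,\dots,z_n$ are $\Q$-linearly independent but the $\omega_{z_j}$ are dependent modulo $\Theta$. Fix a basis of $\Theta$ consisting of forms $\gamma_{F,a}$, and take a shortest relation among these and the $\omega_{z_j}$, with one coefficient equal to $1$. It involves some $\omega_{z_j}$.

Let $D$ satisfy (\ref{der}) with $k_0=\R$, and extend it $\C$-linearly. The Lie derivative $L_D(b\,da)=(Db)\,da+b\,d(Da)$ kills each $\omega_z$. It also kills each $\gamma_{F,a}$, because $F'$ is algebraic and so $d(F'(a))=F''(a)\,da$. Applying $L_D$ to the relation gives a shorter one, so $D$ kills all the coefficients. Letting $D$ vary, we see that they lie in $\C$.

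Let $b_1,\dots,b_m$ be a $\mathbb Z$-basis of the group generated by the coefficients of the $\omega_{z_j}$. The relation becomes
$$\sum_l b_l\frac{du_l}{u_l}=dh+\sum_j c_jF_j'(a_j)\,da_j,$$
where $c_j\in\C$ and each $u_l$ is the exponential of a nonzero integer combination of the $z_j$. In particular $u_1\notin\C$.

This identity holds in a finitely generated extension $L$ of $\C$. Extend $u_1$ to a transcendence basis of $L$, and let $L_0$ be the algebraic closure of the field generated over $\C$ by the other basis elements. View the identity on the curve over $L_0$ with function field $LL_0$. At a zero of $u_1$ the left side has residue $\sum_l b_l\operatorname{ord}(u_l)\ne0$. The right side has no residues, since each $F_j'(a_j)da_j$ is either zero or the pullback of a differential without residues. This is a contradiction.\qed

\vspace{2mm}
Let $\Gamma$ be a divisible ordered group and let $H=k((t^\Gamma))$, with $t$-adic maximal ideal $\m_H$ and residue map $\res$. Extend the restricted analytic functions from $k$ to $H$ by Taylor expansion about the residue. The field $H$ is real closed, and Taylor expansion preserves the identities in the axiomatization of $\Tan$ in \cite[\S2]{DMM}. So $H\models\Tan$ and $k\prec H$.

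\begin{fact}\label{untwist}
Let $\lambda=\sum_{\nu\le r}\eps_\nu\lambda_\nu$ and $\mu=\sum_{\nu\le r}\eps_\nu\mu_\nu$, where $\eps_\nu\in\m_H$ and $\lambda_\nu,\mu_\nu:\n\to k$ are $\Q$-linear. There is an automorphism $\sigma$ of the ordered field $H$ over $\R$, with $\sigma x\in x(1+\m_H)$ for all $x$, such that:
\begin{enumerate}
\item if $\res x\in\n$, then $\sigma(\exp x)=\exp(\sigma x+\lambda(\res x))$, and the same holds for $\sin$ and $\cos$ with $\mu$ in place of $\lambda$;
\item $\sigma(F(x))=F(\sigma x)$ for all integrals of the second kind $F$ and all $x\in[0,1]$.
\end{enumerate}
\end{fact}

\pf Let $\tau=(\tau_1,\dots,\tau_r)$ be variables, let $I$ be the maximal ideal of $k[[\tau]]$, and let $\partial=\sum\tau_\nu\,\partial/\partial\tau_\nu$. A {\em lift} is an $\R$-algebra homomorphism $s:k\to k[[\tau]]$ with $s(a)\equiv a$ modulo $I$. It induces an additive map $s^*:\Omega\to I$ by $s^*(b\,da)=s(b)\,\partial s(a)$.

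We claim that for any linearly independent $\omega_j\in\Omega$ and any $c_j\in I$ there is a lift with $s^*\omega_j=c_j$ for all $j$. By Hensel's lemma, a lift can be prescribed freely on a transcendence basis of $k$ over $\R$, and is determined by these values. If we change them by elements of $I^n$, the new lift $s'$ is congruent to $s$ modulo $I^n$. Modulo $I^{n+1}$ the difference $s'-s$ is a derivation $D:k\to I^n/I^{n+1}$, and every such $\R$-derivation occurs. Moreover
$$s'^*\omega\equiv s^*\omega+n\,\la D,\omega\ra \pmod{I^{n+1}}.$$
Since the $\omega_j$ are independent, the values $\la D,\omega_j\ra$ can be chosen at will. Starting from the inclusion, we correct $s$ one degree at a time and pass to the limit. This proves the claim.

By Fact \ref{ax} there is therefore a lift with
$$s^*\alpha_a=\sum\tau_\nu\lambda_\nu(a),\qquad s^*\beta_a=\sum\tau_\nu\mu_\nu(a),\qquad s^*\Theta=0.$$
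We impose this on $A$ and on a basis of $\Theta$, and it follows for all $a\in\n$ and all of $\Theta$.

Evaluate analytic functions on $k[[\tau]]$ by Taylor expansion. The series $s(\exp a)$ and $\exp(s(a)+\sum\tau_\nu\lambda_\nu(a))$ have the same constant term and the same logarithmic derivative under $\partial$, so they are equal. The same argument applies to $\cos a+i\sin a$.

Next, $s(F^{(m)}(a))=F^{(m)}(s(a))$ for $m\ge1$. This is trivial for $a\in\R$. Otherwise $a$ is transcendental over $\R$, and both sides are the Hensel lift of the same simple root of the algebraic equation for $F^{(m)}$. Now $s^*\gamma_{F,a}=0$ gives $\partial s(F(a))=\partial F(s(a))$, so the equality holds for $m=0$ too.

Finally put
$$\sigma\Big(\sum a_\gamma t^\gamma\Big)=\sum s(a_\gamma)(\eps_1,\dots,\eps_r)\,t^\gamma.$$
By Neumann's lemma, $\sigma$ is a well defined field embedding which commutes with infinite sums, and $\sigma x\in x(1+\m_H)$. So it preserves the order. It is onto because $H$ is an immediate extension of the maximal valued field $\sigma(H)$. Expanding about $\res x$ and using the formulas for $s$, we obtain (1) and (2).\qed

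\head{Twists are o-minimal}
An elementary extension $N$ of $k$ is {\em tame} if every element of the convex hull of $k$ is infinitely close, relative to $k$, to an element of $k$. The resulting residue map is definable in the pair $(N,k)$. Every elementary extension of $\Ran$ is tame, and $H$ is tame over $k$.

\begin{fact}\label{tame}
Let $N_1,N_2$ be proper tame elementary extensions of $k\models\Tan$, and give $k$ any additional structure. Then $(N_1,k)\equiv(N_2,k)$ in the enlarged language.
\end{fact}

\pf The theory of proper tame pairs is complete \cite{DL}, and every subset of $k^n$ definable in the pair is definable in $k$ \cite[Proposition 8.1]{D}. So $k$ is stably embedded, and in a saturated pair every automorphism of $k$ extends to the pair \cite[Appendix, Lemma 1]{CH}. As usual we may pass to saturated models of the two enlarged theories of the same size. The pairs are then isomorphic, and so are the enriched small fields. Composing with a suitable automorphism makes the first isomorphism extend the second.\qed

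\vspace{2mm}
For $N\models\Tan$ and twists $\lambda,\mu$, let $N_{\lambda,\mu}$ be the ordered field $N$ with the restrictions to $[0,1]$ of $\exp_\lambda$, $\sin_\mu$, $\cos_\mu$ and all integrals of the second kind. By the addition laws, the first three are definable on each $[-n,n]$.

\begin{theorem}\label{twist}
The structure $N_{\lambda,\mu}$ is prepared. In particular it is o-minimal.
\end{theorem}

\pf We may assume that $N\neq\R$ and that $\lambda,\mu$ are written with the same $\eps_\nu$. Fix finitely many of the functions and a scheme $\psi$.

Call a window {\em standard} if it is the graph, over a closed subinterval of $[0,1]$, of one of the chosen integrals or of $\exp(x+h)$, $\sin(x+h)$ or $\cos(x+h)$ with $|h|\le1$. Standard windows form a definable family in $\Ran$. So there is $n=n(\psi)$ such that, in every model of $\Tan$, all interpretations of $\psi$ by standard windows are $n$-prepared.

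Consider the pair $(N,\R)$, with the $\lambda_\nu,\mu_\nu$ as additional structure on $\R$. Let $G(\delta)$ be the formula saying that, for all $\eps_1,\dots,\eps_r$ of residue $0$, all $\delta$-instances of $\psi$ for the resulting twisted functions are $n$-prepared. By Fact \ref{local} it suffices to prove $G(1/\ell)$ for all large $\ell$.

If this fails, there are an elementary extension $(N^*,k)$ and a positive infinitesimal $\delta\in k$ such that $G(\delta)$ is false. By Fact \ref{tame}, with $\delta$ named, $G(\delta)$ is false in $(H,k)$, where $H=k((t^\Q))$. Fix witnesses $\eps_\nu\in\m_H$. The maps $\lambda,\mu$ are now defined on all of $k$. Let $\sigma$ be given by Fact \ref{untwist} for their restrictions to $\n$.

The residues of the points under a window of width $\delta$ lie in $a+\n$ for a single real number $a$. Put $h=\sigma^{-1}(\lambda(a))\in\m_H$. If $\res x\in a+\n$, then
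\begin{align*}
\sigma(\exp(x+h))&=e^a\exp\big(\sigma x-a+\lambda(a)+\lambda(\res x-a)\big)\\
&=\exp\big(\sigma x+\lambda(\res \sigma x)\big).
\end{align*}
So a window of width $\delta$ of the twisted exponential is the image under $\sigma$ of a standard window. The addition formulas give the same for $\sin$ and $\cos$, and Fact \ref{untwist}(2) gives it for the integrals. Since $\sigma$ is an automorphism of the ordered field, all $\delta$-instances of $\psi$ are $n$-prepared. This is a contradiction.\qed

\head{The unrestricted exponential}
The next fact adapts the argument of van den Dries, Macintyre and Marker \cite[\S4]{DMM}. We give the proof because our theories need not have archimedean models.

\begin{fact}\label{global}
Let $\CM$ be prepared, and let $\Exp$ be an increasing isomorphism from its additive group onto its positive multiplicative group. Suppose that $\Exp(x)>x$ for all $x$, that $\Exp(1)<3$, and that $\Exp|[0,1]$ is $0$-definable in $\CM$. Then $\la\CM,\Exp\ra$ is o-minimal.
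\end{fact}

\pf Work in a large saturated elementary extension. Let $\mathcal L$ be the language of $\CM$, and write $K\la x\ra$ for $\mathcal L$-definable closure. Let $v$ be the natural valuation. Write $a\prec b$ if $a/b$ is infinitesimal and $a\preceq b$ if it is finite. A {\em unit} is a positive element of value $0$.

The inverse $\Log$ of $\Exp$ maps the units onto the finite elements, and on these $\Log$ and $\Exp$ are given by $\mathcal L$-definable functions. Also $\Log y\prec y$ for infinite $y>0$, since $\Exp(x)>x^2/4$ for $x>0$.

If $K$ is $\mathcal L$-definably closed and $x\notin K$, then by preparation every positive element of $K\la x\ra$ has the form $c|x-\theta|^qu$, with $c,\theta\in K$, $q\in\Q$ and $u$ a unit. Hence:

(a) if $v(x-\theta)\in vK$ for all $\theta\in K$, then $vK\la x\ra=vK$;

(b) if $v(x)\notin vK$, then $vK\la x\ra=vK\oplus\Q v(x)$.

Let $\mathcal I$ be the family of $\mathcal L$-elementary bijections $\sigma:K\to K'$ which commute with $\Log$, where $K,K'$ are small, $\mathcal L$-definably closed and closed under $\Log$. We extend such maps in two steps.

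{\em Step 1.} Let $a\in K$ and $y=\Exp a\notin K$. Then $v(y)\notin vK$. Indeed, if $y=cu$ with $c\in K$ and $u$ a unit, then $\Log u$ is a finite element of $K$, so $u\in K$. The elements $y$ and $\Exp(\sigma a)$ realize corresponding cuts, so $\sigma$ extends to $K\la y\ra$. By (b) the positive elements of $K\la y\ra$ have the form $cy^qu$, with logarithm $\Log c+qa+\Log u$. So the extension is in $\mathcal I$. Iterating, we can make $K$ and $K'$ closed under $\Exp$.

{\em Step 2.} Let $K$ be closed under $\Exp$, let $x\notin K$, and let $x'$ realize the corresponding cut over $K'$. We extend $\sigma$ within $\mathcal I$ so that $\sigma x=x'$.

Put $x_0=x$. If $v(x_n-a_n)\notin vK$ for some $a_n\in K$, put $y_n=|x_n-a_n|$ and $x_{n+1}=\Log y_n$. Otherwise stop. The cut of $x_n$ determines which $a_n$ qualify, and given $a_n$ it determines the cut of $x_{n+1}$. So the elements $\sigma a_n$ produce a parallel sequence $x_n',y_n'$ from $x'$, of the same length and with corresponding cuts.

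Since $v(y_n)\notin vK$, the element $x_{n+1}-b$ is infinite for every $b\in K$. So for $n\ge1$ the element $y_n$ is infinite, and
$$x_{n+1}\prec y_n\preceq x_n,$$
the second relation because otherwise $v(y_n)=v(a_n)$. It follows that for $b\in K$ and rationals $q_m\ne0,q_{m+1},\dots,q_n$, the sum
$$b+q_mx_{m+1}+\dots+q_nx_{n+1}$$
is infinite and has the sign of $b+q_mx_{m+1}$. This is clear if $m=n$. If $m<n$, then $b+q_mx_{m+1}=b'\pm q_my_{m+1}\succeq y_{m+1}$ with $b'\in K$, and the other terms are $\prec y_{m+1}$. Applying $\Exp$, we find that each product $c\prod y_j^{q_j}$, with $0<c\in K$ and some $q_j\neq0$, is infinite or infinitesimal. The same alternative holds for $\sigma(c)\prod (y'_j)^{q_j}$.

Let $K_0=K\la x_p\ra$ if the sequence stops at $x_p$, and $K_0=K$ if it does not stop. By (a) we have $vK_0=vK$, and in the first case we extend $\sigma$ by $x_p\mapsto x_p'$. Put $K_{n+1}=K_n\la y_n\ra$. Suppose inductively that each positive element of $K_n$ has the form $c\,y_0^{q_0}\cdots y_{n-1}^{q_{n-1}}u$, with $c\in K$ and $u$ a unit. By the previous paragraph $v(y_n)\notin vK_n$, and $y_n,y_n'$ realize corresponding cuts. So $\sigma$ extends to $K_{n+1}$, and (b) continues the induction. The union of the $K_n$ contains every $x_n$. By the form of its positive elements it is closed under $\Log$, and $\sigma$ commutes with $\Log$ on it. This completes Step 2.

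Thus $\mathcal I$ is a back-and-forth system, and its members are elementary in the language with $\Exp$. Step 2, applied to the identity on $\CM$, shows that the type of an element over $\la\CM,\Exp\ra$ is determined by its cut. By compactness the structure is o-minimal.\qed

\head{Area}
We now prove Theorem \ref{area}. Take $\lambda=0$ and $\mu(a)=\eps a$, and let $\CM=N_{\lambda,\mu}$. It is o-minimal by Theorem \ref{twist}. If $N\models T_{\rm an,exp}$, we may add $\exp$ by Fact \ref{global}.

Let $f_1,f_2$ be the usual real integrals, interpreted in $N$. The differentials $dx/y$ and $x^2dx/y$ on the curve $y^2=1-x^4$ have no residues. So the functions $f_j(1-u^2)$, which are analytic near $[0,1]$, are integrals of the second kind, and $f_1,f_2$ are definable in $\CM$. The function $\sin_\mu$ maps $[0,(1-\eps)\pi/2]$ increasingly onto $[0,1]$. Let $f_0$ be its inverse, that is,
$$f_0(x)=\arcsin x-\eps\,\st(\arcsin x).$$
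It is definable and continuous, it has the required derivative, and $f_0(1)=(1-\eps)\pi/2$.

For $(r,u)\in(0,1)^2$ put
$$x=ru,\qquad s=r^2\sqrt{\frac{1-u^4}{1-r^4u^4}}.$$
Then $(1-s^2)(1-x^4)=1-r^4$, and $(r,u)\mapsto(x,s)$ is a diffeomorphism of $(0,1)^2$ onto itself with Jacobian $-2r^2/\sqrt{(1-u^4)(1-x^4)}$. Hence the maps
$$\Phi(r,u)=(x,f_0(s)),\qquad \Psi(r,u)=(f_1(u),2f_2(r))$$
both have Jacobian $-2f_1'(u)f_2'(r)$. So $\Phi\circ\Psi^{-1}$ has Jacobian $1$, and it maps $(0,f_1(1))\times(0,2f_2(1))$ onto $(0,1)\times(0,f_0(1))$. Over $\R$, with $\arcsin$ for $f_0$, this proves Euler's identity $2f_1(1)f_2(1)=\pi/2$, and (1) follows. In $\CM$, composing on both sides with diagonal linear maps gives (2).

The equality of the Jacobians also says that the form
$$f_0(s)\,dx-2f_2(r)\,df_1(u)$$
on the $(r,u)$-square is closed. Suppose that it has a primitive $W$ in an o-minimal expansion of an elementary extension. Then
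$$W_r=uf_0(s),\qquad W_u=rf_0(s)-2f_2(r)f_1'(u).$$
For small $\rho>0$ put $g(r)=W(r,1-\rho)-W(r,\rho)$. Uniformly for $u\in[\rho,1-\rho]$, the function $W_u$ tends to $0$ as $r\to0$, and to $f_0(1)-2f_2(1)f_1'(u)$ as $r\to1$. By the mean value theorem,
$$g(1^-)-g(0^+)=(1-2\rho)f_0(1)-2f_2(1)\big(f_1(1-\rho)-f_1(\rho)\big),$$
which tends to $-\eps\pi/2$ as $\rho\to0$. On the other hand $|g'|\le f_0(1)$, and $g'$ tends to $0$ with $\rho$, uniformly on each $(0,r_1]$ with $r_1<1$. So the same difference tends to $0$. This contradiction proves (3).\qed

\head{Schanuel's conjecture}
To prove Theorem \ref{schanuel}, assume that (1) fails for $a_1,\dots,a_n$. We construct an o-minimal exponential field whose restricted reduct is not elementarily equivalent to the real restricted exponential field. This refutes both (2) and (3).

We first make the counterexample definable, by a known reduction (compare \cite{Ki}). Let $C\subseteq\R$ be the set of elements $0$-definable in the real restricted exponential field. After a rational change of basis, we may assume that $a_1,\dots,a_m\in C$ and that the other $a_j$ are $\Q$-linearly independent modulo $C$. The derivations (\ref{der}) of $\R$ over $C$ satisfy $De^x=e^xDx$, and their common field of constants is $C$. By Ax's theorem \cite[Theorem 3]{Ax}, the last $n-m$ of the $a_j$, together with their exponentials, have transcendence degree at least $n-m$ over $C$. So $a=(a_1,\dots,a_m)$ is itself a counterexample.

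Let $V$ be the Zariski closure of $(a,e^a)$ over $\Q$. Then $\dim V<m$, so the set
$$Y=\{\log y-x:\ (x,y)\in V(\R),\ y_1,\dots,y_m>0\}\subseteq\R^m,$$
which is definable in $\R_{\exp}$, has dimension less than $m$. There is $w\in\R^m$ with $\rho w\notin Y$ for all small $\rho>0$. For otherwise, by o-minimality, the set $\{(w,\rho):\rho>0,\ \rho w\in Y\}$ would have interior, and then so would $Y$.

Take $N\models T_{\rm an,exp}$ with a positive infinitesimal $\eps$. Then $\eps w\notin Y(N)$. Since the $a_j$ are independent, there is a twist $\lambda$ with $\lambda(a_j)=\eps w_j$. Extend $\st$ to a $\Q$-linear map $p:N\to\R$, and put
$$E(x)=\exp(x+\lambda(px)).$$
The map $x\mapsto x+\lambda(px)$ is an increasing additive bijection which moves points infinitesimally and fixes $\m$ pointwise. So $E'=E$, and $E$ satisfies the hypotheses of Fact \ref{global} over the prepared structure $N_{\lambda,0}$. Hence $\la N,<,+,\cdot,E\ra$ is an o-minimal exponential field.

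Suppose that its restricted reduct is elementarily equivalent to the real one. The formula defining $a$ then defines a tuple $\tilde a$ with $(\tilde a,E(\tilde a))\in V$. It satisfies the same rational bounds as $a$, so $\st\tilde a=a$. But then $\eps w=\log E(\tilde a)-\tilde a\in Y(N)$, a contradiction.\qed

\head{All restricted exponentials}
We turn to Theorem \ref{all}. Write $N_\lambda$ for the structure in clause (1). By Theorem \ref{twist} it is an o-minimal restricted exponential field. The model completeness theorem of \cite{BG} says in particular that every formula is equivalent to an existential one, the same in all o-minimal restricted exponential fields.

\begin{fact}\label{embed}
Let $\CM$ be an o-minimal restricted exponential field, and suppose that $\CM\models\chi(b)$. There are $N\models\Tan$, a twist $\lambda$ and an embedding of ordered fields $\iota:\Q(b)\to N$ such that $N_\lambda\models\chi(\iota b)$.
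\end{fact}

\pf Extend $E$ from $(-1,1)$ to all finite elements by the addition law. We may take $\chi$ existential, with $E$ applied only to variables. Choose a real closed subfield $K\subseteq\CM$ of finite transcendence degree containing $b$, the witnesses, and the values of $E$ which occur. Let $X$ be the $\Q$-span of the arguments of $E$ in $(-1,1)$ which occur. Then $E(X)\subseteq K$. It suffices to find $\iota:K\to N$ and $\lambda$ with $\iota E(x)=\exp_\lambda(\iota x)$ on $X$.

Let $v$ be the natural valuation, $\Gamma=vK$ and $N=\R((t^\Gamma))$. By Kaplansky's embedding theorem there is an order preserving $\iota:K\to N$ which respects $v$. For any such $\iota$ put
$$\eta(x)=\log\iota E(x)-\iota x\qquad(x\in X).$$
This map is $\Q$-linear. Taylor's formula in $\CM$ shows that $\eta(x)$ is infinitesimal, and that $v(\eta(x))\ge m\,v(x)$ for all $m$ when $x$ belongs to the subspace $X_0$ of infinitesimals in $X$. If $\eta$ vanishes on $X_0$, then $\eta=\lambda\circ\st$ for a twist $\lambda$, and we are done.

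The group $\Gamma$ has finitely many convex subgroups $0=\Delta_0\subset\dots\subset\Delta_d=\Gamma$. We arrange by induction on $j$ that $v(\eta(x))>\Delta_j$ for all $x\in X_0$. The case $j=0$ holds already, and the case $j=d$ is what we need.

Assume the statement for $j<d$. Identify $N$ with $H=k((t^{\Gamma/\Delta_j}))$, where $k=\R((t^{\Delta_j}))$. Let $X_1=\{x\in X_0:v(x)>\Delta_j\}$, and let $X_2$ be a complement of $X_1$ in $X_0$. The map $x\mapsto\res\iota x$ embeds $X_2$ in $\n$, and $\eta(X_2)\subseteq\m_H$. So on $X_2$ we can write $\eta(x)=\lambda'(\res\iota x)$, with $\lambda'$ as in Fact \ref{untwist}. Take the resulting $\sigma$ and put $\iota'=\sigma^{-1}\iota$. For $x\in X_2$,
$$\sigma(\exp\iota'x)=\exp(\iota x+\eta(x))=\iota E(x),$$
so the new map $\eta$ vanishes on $X_2$. On $X_1$ its values have valuation greater than $\Delta_{j+1}$, by the Taylor estimate. This completes the induction.\qed

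\vspace{2mm}
Clause (1) of Theorem \ref{all} is the case of a sentence. For (2), fix a scheme $\psi$, and let $n(\psi)$ be as in the proof of Theorem \ref{twist}. Let $G(\delta)$ now say that all $\delta$-instances of $\psi$, for the function $E$ on $[0,1]$, are $n(\psi)$-prepared.

In every $N_\lambda$ a window of infinitesimal width is standard, because $\st$ is constant under it. So $G(\delta)$ holds there for all positive infinitesimal $\delta$. By Fact \ref{embed}, applied to $\neg G(\delta)$, the same is true in every o-minimal restricted exponential field. Given such a field $\CM$, apply this to its elementary extensions. By compactness $\CM\models G(1/\ell)$ for all large $\ell$. By Fact \ref{local}, $\CM$ is prepared, and hence polynomially bounded.\qed

\head{A question}
Hrushovski and Peterzil \cite{HP} asked for a restricted class of o-minimal structures in which every o-minimally satisfiable sentence can be realized. Theorem \ref{all} supplies such a class for sentences about the restricted exponential. Theorem \ref{area} shows that a class which works for all sentences must contain structures in which area is not invariant, and fields other than $\R((t^\Gamma))$. The general problem remains open. Do twists, of the kind used in the proof of Theorem \ref{schanuel}, realize every sentence true in some unrestricted o-minimal exponential field? More generally, do they suffice for sentences about solutions of algebraic differential equations?

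\vspace{3mm}
Two recent arguments are related to ours. Berarducci and Gallinaro \cite{BG} lift solutions of exponential equations from a residue field under a Schanuel hypothesis. Johnson \cite{Jo} uses a Schanuel property to construct a derivation with prescribed behavior, and from it a weakly o-minimal field with a nowhere differentiable function.

\end{document}
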